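\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.3cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem \ref{free}}
\newtheorem*{thmb}{Theorem \ref{fixed}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathbb V}
\newcommand{\eps}{\varepsilon}

\title[Siegel cusp forms exist in almost all cohomological weights]{Siegel cusp forms of level one exist in all but finitely many cohomological weights}
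\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider all pairs $(g,k)$ in which $k=(k_1\geq\dots\geq k_g)$ is a sequence of integers with even sum and $k_g\geq g+1$. We show that for all but finitely many of them there is a nonzero cusp form of weight $k$ for $\Sp_{2g}(\Z)$, and that there is no exception with $g\geq 1920$. Consequently, among all symplectic local systems of even weight on all the moduli spaces $\A_g$, only finitely many have an Euler characteristic of Tate type. The cusp forms are theta series twisted by a spinor norm.
\end{abstract}

\maketitle

\section{Introduction}

The weight of a Siegel modular form of degree $g$ is an irreducible representation of $\GL_g(\C)$, or equivalently a sequence of integers $k=(k_1\geq\dots\geq k_g)$. Let us call $k$ \emph{cohomological} if $k_g\geq g+1$ and $|k|=k_1+\dots+k_g$ is even. For the full modular group $\Gamma_g=\Sp_{2g}(\Z)$ the parity condition is forced by the element $-1$. The inequality picks out the weights of the holomorphic discrete series. Cusp forms of these weights make up the last step of the Hodge filtration on the cohomology of the symplectic local systems $\V_\lambda$ on $\A_g$, the moduli space of principally polarized abelian varieties \cite{FC}.

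The most basic question about the space of cusp forms $S_k(\Gamma_g)$ is whether it is zero. If one may shrink the group, then limit multiplicity formulas supply many cusp forms \cite{Savin}, but at level one there are exceptional weights. For $g=1$ they are $2,4,6,8,10$ and $14$. In degree two there are the dimension formulas of Igusa and Tsushima \cite{Igusa,Tsushima}. Ta\"ibi \cite{Taibi} and Chenevier--Ta\"ibi \cite{CT} obtained such formulas for $g\leq 8$, using the trace formula, Arthur's classification and a computer, and \cite{CT} also treats the scalar weights up to $13$ in every degree. One learns for instance that the scalar weight $g+1$ is exceptional for each $g\leq 10$.

In arbitrary degree much less is known. Poincar\'e series converge absolutely for $k_g>2g$, and their nonvanishing has been established when the weight is large enough in terms of $g$, see e.g.\ \cite{KST,Zunar}. Liftings such as Ikeda's \cite{Ikeda} reach weights of a special shape. Theta series have long been used to produce cusp forms of large degree in particular weights \cite{Maass,BFW}, but even unimodular lattices exist only in ranks divisible by $8$, and it is usually hard to tell whether a given theta series vanishes. On the cohomological side, Canning, Petersen and Ta\"ibi \cite{CPT} recently used Arthur's classification to decide when the cohomology of $\A_g$, or of a fibered power of the universal abelian variety, is of Tate type. This gives non-Tate cohomology for some $\V_\lambda$ in every degree. As far as we know it has remained open whether the exceptional weights ever run out, and there was no $g$ for which cusp forms were known to exist in every cohomological weight.

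In this paper we prove that there are only finitely many exceptions altogether:
\begin{quote}
\emph{The space $S_k(\Gamma_g)$ is nonzero for all but finitely many pairs $(g,k)$ with $k$ cohomological. It is nonzero for every cohomological $k$ once $g\geq 1920$.}
\end{quote}
The main point is the uniformity in $g$. We do not determine the finite set of exceptions, and the number $1920$ is presumably far from optimal. The proof uses neither the trace formula nor Arthur's classification.

We work with even lattices of rank $2g+2$ and prime determinant $p$, which exist for every $g$. Their usual theta series have level $p$. After the terms are weighted by a sign coming from the spinor norm modulo $p$, one gets cusp forms of level one, and all cohomological weights arise in this way. To exclude cancellation we look for a Fourier coefficient to which only one pair of terms contributes. For large $g$ a lattice with such a coefficient can be built by Kneser's neighbour method, and it serves for all weights at once.

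The same argument shows that in large degree the small primitive Fourier coefficients of a cusp form can be prescribed at will. It also follows that only finitely many $\V_\lambda$ of even weight have an Euler characteristic of Tate type.

\subsection{Conventions}
We write $\rho_k\colon\GL_g(\C)\to\GL(V_k)$ for the irreducible representation of highest weight $k$. For cohomological $k$ we always put $\lambda_i=k_i-g-1$. Then $\rho_k=\det^{g+1}\otimes\rho_\lambda$, where $\rho_\lambda$ acts on $V_k$ and is polynomial, so that it is defined on all $g\times g$ matrices. Modular forms are invariant under the action $(F|\gamma)(Z)=\rho_k(CZ+D)^{-1}F(\gamma Z)$, where $(C\ D)$ is the bottom block row of $\gamma$.

By a \emph{Gram matrix} we mean a positive definite symmetric integral $g\times g$ matrix with even diagonal. The Fourier expansion of a cusp form is $F(Z)=\sum_T a_F(T)e^{\pi i\tr(TZ)}$, summed over Gram matrices. For $A\in\GL_g(\Z)$ we call $T$ and $A^tTA$ \emph{equivalent}, and we have $a_F(A^tTA)=\rho_k(A^t)a_F(T)$. So $a_F(T)$ lies in the subspace $V_k^T$ of vectors fixed by $\rho_k(A^t)$ for all $A\in\Aut(T)$. The \emph{norm} of a vector $y$ is $(y,y)$.

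\section{The main theorems and their consequences}

We shall detect cusp forms by their Fourier coefficients. The space $V_k^T$ can be zero if $T$ has many automorphisms, but it is all of $V_k$ if $\Aut(T)=\{\pm1\}$ and $|k|$ is even. We therefore need such a $T$, with entries that stay bounded as $g$ grows.

\begin{lem}\label{rigid}
Let $T_0$ be the tridiagonal $g\times g$ matrix with diagonal $(4,6,\dots,6)$ and with ones next to the diagonal. Then $T_0$ is a Gram matrix and $\Aut(T_0)=\{\pm1\}$.
\end{lem}

\begin{proof}
Subtracting $\sum_{i<g}(y_i+y_{i+1})^2$ shows that $y^tT_0y\geq 3y_1^2+4\sum_{i>1}y_i^2$. So the nonzero vectors of norm at most $6$ are the $\pm e_i$, and every automorphism is a signed permutation. It fixes $\pm e_1$, the only vectors of norm $4$, and then successively $\pm e_2,\pm e_3,\dots$. The signs agree because consecutive basis vectors have inner product $1$.
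\end{proof}

In Section \ref{theta} we construct a family of cusp forms in each cohomological weight. In Section \ref{short} we prove the following result about their coefficients.

\begin{thma}
Let $R\geq2$ be an integer, let $g\geq 320R$, and let $k$ be cohomological. Let $T_1,\dots,T_r$ be pairwise inequivalent Gram matrices, all nonzero modulo $3$, whose diagonal entries are at most $R$. Then $F\mapsto(a_F(T_i))_i$ maps $S_k(\Gamma_g)$ onto $\bigoplus_iV_k^{T_i}$.
\end{thma}

This leaves finitely many degrees. The same family of cusp forms takes care of them, by an estimate given in Section \ref{large}.

\begin{thmb}
For each $g\geq1$ there are only finitely many cohomological weights $k$ with $S_k(\Gamma_g)=0$.
\end{thmb}

\begin{cor}\label{main}
There are only finitely many pairs $(g,k)$ with $k$ cohomological and $S_k(\Gamma_g)=0$. None of them has $g\geq1920$.
\end{cor}

\begin{proof}
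For $g\geq1920$, Theorem \ref{free} with $R=6$ shows that $F\mapsto a_F(T_0)$ maps $S_k(\Gamma_g)$ onto $V_k$. For the other degrees use Theorem \ref{fixed}.
\end{proof}

\begin{rem}
A lower bound for $k_g$ of roughly this size cannot be avoided. By Weissauer's vanishing theorem \cite{Weissauer}, we have $S_k(\Gamma_g)=0$ whenever $k_g\leq g-2$ and $k_{g-1}\geq k_g+2$.
\end{rem}

Now let $\V_\lambda$ be the local system on $\A_g$ attached to the representation of $\Sp_{2g}$ of highest weight $\lambda$, viewed as a variation of Hodge structure of weight $|\lambda|$. Its cohomology is zero for odd $|\lambda|$. Let
\[ \mathbf e(\A_g,\V_\lambda)=\sum_i(-1)^i[H^i_c(\A_g,\V_\lambda)] \]
in the Grothendieck group of mixed Hodge structures. We say that this class is \emph{of Tate type} if it is an integral combination of the classes $[\Q(-j)]$.

\begin{cor}
There are only finitely many pairs $(g,\lambda)$ with $|\lambda|$ even for which $\mathbf e(\A_g,\V_\lambda)$ is of Tate type. None of them has $g\geq1920$.
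\end{cor}

\begin{proof}
Put $N=\dim\A_g$ and $w=N+|\lambda|$. We use the following facts from \cite[Theorem VI.5.5]{FC}; see also \cite{vdG}. The Hodge types $(a,b)$ occurring in $H^i_c(\A_g,\V_\lambda)$ satisfy $a,b\geq0$ and $a+b\leq i+|\lambda|$. The piece $\gr_F^0H^i_c$ is the $i$th cohomology of a coherent sheaf on a toroidal compactification, so it is zero for $i>N$. Finally $F^wH^N_c\cong S_k(\Gamma_g)$. Thus the conjugate types $(w,0)$ and $(0,w)$ can occur only for $i=N$, and the multiplicity of $(w,0)$ in $\mathbf e(\A_g,\V_\lambda)$ is $(-1)^N\dim S_k(\Gamma_g)$. Now apply Corollary \ref{main}.
\end{proof}

Using many matrices at once gives a lower bound for the dimension which is again uniform in the weight.

\begin{cor}
If $g$ is sufficiently large, then $\dim S_k(\Gamma_g)\geq 2^{g^2/1300}\dim V_k$ for every cohomological $k$.
\end{cor}

\begin{proof}
Let $R$ be the largest even integer not exceeding $g/320$, and let $b=\lfloor R/4\rfloor-2$. Consider the symmetric matrices $T$ with
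\[ T_{ii}=R,\qquad T_{12}=3,\qquad T_{i,i+1}=2\quad(i\geq2), \]
with $T_{ij}\in\{0,1\}$ for $2\leq|i-j|\leq b$, and with all other entries zero. The off-diagonal entries in a row add up to at most $2b+3<R/2$. So all eigenvalues exceed $R/2$, and the vectors of norm $R$ are the $\pm e_i$. An equivalence between two such matrices is therefore a signed permutation. It respects the path formed by the entries $3,2,\dots,2$, so it is $\pm1$. Hence Theorem \ref{free} applies to the set of all these matrices, and $V_k^T=V_k$ for each of them. The number of free entries is $\sum_{d=2}^b(g-d)$, which exceeds $g^2/1300$ for large $g$.
\end{proof}

\section{Theta series twisted by the spinor norm}\label{theta}

Fix $g\geq1$. Put $p=5$ if $g$ is odd and $p=7$ if $g$ is even, and let $\chi$ be the Legendre symbol modulo $p$. Then $\chi(-1)=(-1)^{g+1}$. For general facts about quadratic forms we refer to \cite{OMeara}.

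\subsection{The lattices}
Call a lattice $M$ of full rank in Euclidean space $\R^{2g+2}$ \emph{admissible} if it is even and has determinant $p$. Such lattices exist for every $g$. In ranks $2$, $4$ and $6$ one can take $\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$, $A_4$ and $A_6$. In rank $8$, take the Cartan matrix of $E_8$ and raise the diagonal entry at the end of the long arm from $2$ to $4$, which makes the determinant $1+2\det E_7=5$. In higher rank one adds copies of $E_8$.

If $M$ is admissible with dual lattice $M^\vee$, then
\[ W=M/pM^\vee \]
is a nondegenerate quadratic space of dimension $2g+1$ over $\F_p$. Let $I\subset W^g$ be the set of ordered bases of $g$-dimensional totally isotropic subspaces. We regard an element $x\in M^g$ as a $(2g+2)\times g$ matrix, and we call it a \emph{frame} if its image in $W^g$ belongs to $I$. For a frame we have $x^tx=pT$ with $T$ a Gram matrix. We call a frame \emph{primitive} if its columns span a direct summand of $M$.

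\begin{lem}\label{embed}
For every Gram matrix $T$ there are an admissible lattice $M$ and a primitive frame $x\in M^g$ with $x^tx=pT$.
\end{lem}

\begin{proof}
Let $L$ be any admissible lattice and put $S=pT$. Since $2g+2\geq g+3$, the Hasse--Minkowski theorem gives an $x\in(L\otimes\Q)^g$ with $x^tx=S$. Let $\Sigma$ be a finite set of primes, containing $p$, such that for $\ell\notin\Sigma$ the columns of $x$ span a direct summand of $L_\ell=L\otimes\Z_\ell$.

For $\ell\in\Sigma$, the lattice $L_\ell$ has an even unimodular orthogonal summand of rank at least $2g+1$. So it contains $g$ mutually orthogonal hyperbolic planes, with standard bases $e_i,f_i$. The vectors
\[ y_i=e_i+\tfrac12S_{ii}f_i+\sum_{j<i}S_{ij}f_j \]
satisfy $(y_i,y_j)=S_{ij}$. They are independent in $L_\ell/\ell L_\ell^\vee$, because $(y_i,f_j)=\delta_{ij}$. By Witt's theorem some isometry $h_\ell$ of $L\otimes\Q_\ell$ carries them to the columns of $x$. Let $M\subset L\otimes\Q$ be the lattice with $M_\ell=h_\ell L_\ell$ for $\ell\in\Sigma$ and $M_\ell=L_\ell$ otherwise. It has the required properties, as these can be checked locally.
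\end{proof}

\subsection{The sign of a frame}
For a function $\phi$ on $W^g$ define
\[ \widehat\phi(v)=|W|^{-g/2}\sum_{w\in W^g}\phi(w)\,e^{-2\pi i\sum_j(v_j,w_j)/p}. \]

\begin{lem}\label{sign}
There is a function $\eps\colon W^g\to\{0,\pm1\}$ with support $I$, such that $\widehat\eps$ is a multiple of $\eps$ and
\[ \eps(wA)=\chi(\det A)\,\eps(w)\qquad\text{for } A\in\GL_g(\F_p). \]
\end{lem}

\begin{proof}
Let $\sn\colon\SO(W)\to\{\pm1\}$ be the spinor norm. It sends the product of the reflections in $a_1,\dots,a_{2r}$ to $\prod_j\chi((a_j,a_j))$. Consider the functions $\phi$ on $W^g$ with
\begin{equation}\label{equiv}
\phi(hw)=\sn(h)\phi(w)\qquad\text{for all }h\in\SO(W).
\end{equation}
We claim that they form a one-dimensional space. Let $w\in W^g$, and let $U$ be the span of its entries. Write $d$ for the dimension of $U$ and $r$ for that of its radical.

If $w\notin I$, then $d+r\leq2g-1$. The form on $U^\perp$ has rank $2g+1-d-r\geq2$, so $U^\perp$ contains a nondegenerate plane. This plane represents both a nonzero square and a nonsquare. The product of the two corresponding reflections fixes $w$ and has spinor norm $-1$. Hence every solution of \eqref{equiv} vanishes at $w$.

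If $w\in I$, then $U^\perp/U$ is an anisotropic line, so $w$ is fixed by a reflection. By Witt's theorem it follows that $I$ is a single orbit of $\SO(W)$. An element of $\SO(W)$ fixing $w$ acts trivially on $U$ and on $W/U^\perp$, and therefore on $U^\perp/U$. So it has $p$-power order and trivial spinor norm. This proves the claim, and shows that the solutions are the multiples of a function $\eps$ with values $\pm1$ on $I$ and $0$ elsewhere.

The Fourier transform commutes with $\SO(W)$, so $\widehat\eps$ also satisfies \eqref{equiv} and is a multiple of $\eps$. For the last assertion let $w\in I$, and write $W$ as the sum of $U$, a totally isotropic subspace dual to $U$, and a line orthogonal to both. Then $wA=h_Aw$ with $h_A=A\oplus(A^t)^{-1}\oplus1$. The character $A\mapsto\sn(h_A)$ is trivial on $\SL_g(\F_p)$, which is generated by elements of order $p$. On a hyperbolic plane with standard basis $e,f$, the isometry $\mathrm{diag}(a,a^{-1})$ is a product of the reflections in $e-f$ and $e-af$, so its spinor norm is $\chi(a)$. Thus $\sn(h_A)=\chi(\det A)$.
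\end{proof}

We fix such an $\eps$ and pull it back to $M^g$, where it is supported on the frames.

\subsection{Modularity}
Let $k$ be cohomological. For a complex $(2g+2)\times g$ matrix $\xi$ with $\xi^t\xi=0$ and a vector $u\in V_k$, put
\begin{equation}\label{P}
P(x)=\rho_\lambda(x^t\xi)\,u.
\end{equation}
These are the usual pluriharmonic coefficients of vector-valued theta series \cite{KV,Freitag}. They satisfy $P(xA)=\rho_\lambda(A^t)P(x)$. Since $\chi(\det A)=(\det A)^{g+1}$ for $A\in\GL_g(\Z)$, we obtain
\begin{equation}\label{units}
\eps(xA)P(xA)=\rho_k(A^t)\,\eps(x)P(x)\qquad\text{for }A\in\GL_g(\Z).
\end{equation}

\begin{prop}\label{modular}
For every admissible $M$ and every $P$ as in \eqref{P}, the series
\[ \Theta(Z)=\sum_{x\in M^g}\eps(x)P(x)\,e^{\pi i\tr(x^txZ)/p} \]
belongs to $S_k(\Gamma_g)$.
\end{prop}

\begin{proof}
The series converges absolutely and locally uniformly. Only frames contribute, so all exponents $x^tx/p$ are Gram matrices. Thus $\Theta$ is invariant under integral translations, and it is cuspidal if it is modular. The group $\Gamma_g$ is generated by the translations and by $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so we must show that $\Theta|J=\Theta$.

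For any complex $(2g+2)\times g$ matrix $\eta$, integration over the real matrices $y$ of that size gives
\[ \int e^{\pi i\tr(y^tyZ)+2\pi i\tr(y^t\eta)}\,dy=\det(Z/i)^{-g-1}e^{-\pi i\tr(\eta^t\eta Z^{-1})}. \]
Replace $\eta$ by $\eta+\xi A$, with $A$ a variable $g\times g$ matrix. The integrand is multiplied by $e^{2\pi i\tr(y^t\xi A)}$. As $\xi^t\xi=0$, the right-hand side is multiplied by $e^{-2\pi i\tr(Z^{-1}\eta^t\xi A)}$. Taking derivatives at $A=0$, we find that the Fourier transform of $f(y)=P(y)e^{\pi i\tr(y^tyZ)}$ is
\[ \widehat f(\eta)=\det(Z/i)^{-g-1}\rho_\lambda(-Z^{-1})P(\eta)\,e^{-\pi i\tr(\eta^t\eta Z^{-1})}. \]

The lattice $\Lambda=p^{-1/2}M$ contains its dual, with quotient $W$. Poisson summation on each coset of $(\Lambda^\vee)^g$ yields
\[ \sum_{y\in\Lambda^g}\eps(y)f(y)=\sum_{\eta\in\Lambda^g}\widehat\eps(\eta)\widehat f(\eta). \]
Since $P$ is homogeneous and $\widehat\eps$ is a nonzero multiple of $\eps$, this says that $\Theta|J=c\,\Theta$ for a constant $c\neq0$. Let $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\in\Gamma_g$. Then $\Theta$ is fixed by $\tau$, and hence also by $J\tau J^{-1}$. But $J=\tau\cdot J\tau J^{-1}\cdot\tau$, so $\Theta$ is fixed by $J$.
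\end{proof}

\begin{rem}
For $g=1$ and $M=A_4$, the Vandermonde determinant is a linear combination of polynomials \eqref{P} with $\lambda=10$. The resulting series is the expression for Ramanujan's $\Delta$ found by Dyson and Macdonald \cite{Dyson,Macdonald}, and $\eps$ is then a well-known invariant of the Weil representation of $\SL_2(\Z)$, see \cite{MS}. In general, Lemma \ref{sign} is an instance of the theta correspondence between $\Sp_{2g}(\F_p)$ and $\mathrm O_{2g+1}(\F_p)$, for which see e.g.\ \cite{AM}, and we claim no novelty for it. The advantage of $\eps$ for us is that it gives cuspidality in the lowest weight $g+1$, with no congruence condition on $g$.
\end{rem}

\section{Lattices with prescribed short vectors}\label{short}

The coefficient $a_\Theta(T)$ is a signed sum over the frames $x$ with $x^tx=pT$. We want to choose $M$ so that all these frames span the same sublattice. It is enough that this sublattice should contain every short vector of $M$, and we shall remove the other short vectors one at a time by passing to $3$-neighbours \cite{Kneser}. (Neighbours were used by Bacher \cite{Bacher} for the related purpose of constructing lattices without automorphisms.) Each step can be made without creating new short vectors, because the number of neighbours is exponential in $g$, while the number of short vectors is polynomial.

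The latter fact is due, in a slightly sharper form, to Regev and Stephens-Davidowitz \cite{RS}. The argument goes back to \cite{DGS}.

\begin{lem}\label{count}
A positive definite integral lattice of rank $m$ has at most $\binom{m+2n}{2n}$ vectors of norm at most $n$.
\end{lem}

\begin{proof}
To a vector $y$ of norm $a\leq n$ attach the polynomial $f_y(z)=\prod_{j=-a}^{a-1}((y,z)-j)$. It is nonzero at $y$, and by the Cauchy--Schwarz inequality it vanishes at every other lattice vector of norm at most $a$. So the $f_y$ are linearly independent polynomials of degree at most $2n$ in $m$ variables.
\end{proof}

Suppose that $R\geq2$ and $g\geq320R$. We apply the lemma with $n=63R\geq9pR$. The binomial theorem gives $\binom{m+d}{d}\leq(6/5)^m6^d$, and we have $126R\leq2g/5$ and $6^{2/5}<2.05$. As $g\geq640$, every admissible $M$ satisfies
\begin{equation}\label{few}
\#\{y\in M:(y,y)\leq9pR\}\leq1.44\cdot(1.44\cdot2.05)^g<3^{g-2}.
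\end{equation}

\begin{prop}\label{neighbour}
Let $R\geq2$ be an integer, let $g\geq320R$, and let $T$ be a Gram matrix which is nonzero modulo $3$. Then $M$ and $x$ in Lemma \ref{embed} can be chosen so that every vector of $M$ of norm at most $pR$ lies in the sublattice $X$ spanned by the columns of $x$.
\end{prop}

\begin{proof}
Start with any $M$ and $x$ as in Lemma \ref{embed}. Call a lattice vector \emph{stray} if it has norm at most $pR$ and is not in $X$. Suppose that $z\in M$ is stray. Since $M/X$ is free, there is a largest $j\geq0$ with $z\in X+3^jM$. We shall find an admissible lattice $M'$ such that
\begin{enumerate}
\item[(i)] $x$ is a primitive frame of $M'$;
\item[(ii)] every stray vector of $M'$ lies in $M$;
\item[(iii)] $z\notin X+3^jM'$.
\end{enumerate}
After at most $j+1$ such steps $z$ has left the lattice, and no stray vector has entered it. The proposition then follows by induction on the number of stray vectors.

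Write $z\in X+3^jw$ with $w\in M$, and use bars for reduction modulo $3$. The space $\overline M=M/3M$ is nondegenerate, $\overline X$ has dimension $g$, and $\overline w\notin\overline X$. Let $U=\overline X^\perp$. This space has dimension $g+2$, and the linear form $(\,\cdot\,,\overline w)$ is nonzero on it. The radical of $U$ is $U\cap\overline X$, which has dimension less than $g$ because $pT$ is nonzero modulo $3$. So the quotient of $U$ by its radical is nondegenerate of dimension at least $3$. It is then isotropic, and is spanned by its isotropic vectors. Consequently there is an isotropic $v_0\in U$ outside the radical with $(v_0,\overline w)\neq0$. Choose $u_0\in U$ with $(v_0,u_0)\neq0$, and consider the equations
\[ (\overline v,\overline v)=0,\qquad(\overline v,\overline w)=(v_0,\overline w),\qquad(\overline v,u_0)=(v_0,u_0) \]
for $\overline v\in U$. Warning's second theorem \cite{Warning} says that a solvable system of equations in $n$ variables over $\F_q$, whose degrees add up to $d<n$, has at least $q^{n-d}$ solutions. So our system has at least $3^{g-2}$ solutions. By \eqref{few} we can choose a solution $\overline v$ which is not the reduction of any vector of norm at most $9pR$. The third equation ensures that $\overline v\notin\overline X$.

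Lift $\overline v$ to $v\in M$. Replacing $v$ by $v+3y$ changes its inner product with a column $x_i$ of $x$ by $3(y,x_i)$, and changes $(v,v)$ by $6(y,v)$ modulo $9$. The vectors $\overline x_1,\dots,\overline x_g,\overline v$ are independent, so we can arrange that
\[ (v,X)\subset9\Z\qquad\text{and}\qquad(v,v)\in18\Z. \]
Now put
\[ M_v=\{y\in M:(y,v)\in3\Z\},\qquad M'=M_v+\Z\cdot\tfrac13v. \]
The lattice $M'$ is even, and $M_v$ has index $3$ in both $M$ and $M'$. So $M'$ is admissible. Observe that
\begin{equation}\label{new}
3y\equiv\pm v\pmod{3M}\qquad\text{for every }y\in M'\setminus M_v.
\end{equation}

We have $X\subset M_v$, and $x$ is a frame of $M'$ because $M'\otimes\Z_p=M\otimes\Z_p$. If $y\in M'\cap\Q X$, then $3y\in M\cap\Q X=X$. Since $\overline v\notin\overline X$, it follows from \eqref{new} that $y\in M_v$, and so $y\in X$. This proves (i). By \eqref{new} and the choice of $\overline v$, every vector of $M'\setminus M_v$ has norm greater than $pR$, which proves (ii). Finally, suppose that $z\in X+3^jw'$ with $w'\in M'$. Then $3(w-w')\in M\cap\Q X=X$, so that $(w-w',v)\in3\Z$. We also have $(w',v)=3(w',\frac13v)\in3\Z$. Hence $(w,v)\in3\Z$, contrary to the choice of $\overline v$. This proves (iii).
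\end{proof}

We can now prove the first of the two theorems announced in Section 2.

\begin{thm}\label{free}
Let $R\geq2$ be an integer, let $g\geq 320R$, and let $k$ be cohomological. Let $T_1,\dots,T_r$ be pairwise inequivalent Gram matrices, all nonzero modulo $3$, whose diagonal entries are at most $R$. Then $F\mapsto(a_F(T_i))_i$ maps $S_k(\Gamma_g)$ onto $\bigoplus_iV_k^{T_i}$.
\end{thm}

\begin{proof}
Fix $i$, take $M$ and $x$ from Proposition \ref{neighbour} with $T=T_i$, and form the cusp form $\Theta$ of Proposition \ref{modular}. If $y\in M^g$ satisfies $y^ty=pT_j$, then its columns have norm at most $pR$. So $y=xA$ for an integral matrix $A$ with $A^tT_iA=T_j$. For $j\neq i$ this forces $|\det A|>1$. Therefore
\begin{equation}\label{triangular}
a_\Theta(T_j)=0\qquad\text{if }j\neq i\text{ and }\det T_j\leq\det T_i.
\end{equation}
For $j=i$ we get from \eqref{units} that
\[ a_\Theta(T_i)=\eps(x)\sum_{A\in\Aut(T_i)}\rho_k(A^t)P(x). \]
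The orthogonal complement of $X$ has dimension $g+2$, so there is a real matrix $x'$ with $x^tx'=0$ and $x'^tx'=x^tx$. The matrix $\xi=x+\sqrt{-1}\,x'$ satisfies $\xi^t\xi=0$, and for this choice $P(x)=\rho_\lambda(pT_i)u$. As $u$ varies, $P(x)$ runs through $V_k$, and so $a_\Theta(T_i)$ runs through $V_k^{T_i}$. In view of \eqref{triangular} we can thus adjust the coefficients one after another, in order of increasing determinant.
\end{proof}

\section{Large weights in a fixed degree}\label{large}

For small $g$ we cannot get rid of the unwanted frames. Instead we choose $P$ so that their contribution decays exponentially with $\lambda_1$.

Fix $g$, and apply Lemma \ref{embed} to the matrix $T_0$ of Lemma \ref{rigid}. We obtain an admissible $M$ and a primitive frame $x$. Let $E\subset\R^{2g+2}$ be the span of the columns of $x$, and let $Y$ be the finite set of all $y\in M^g$ with $y^ty=pT_0$ and $y\neq\pm x$. No $y\in Y$ has all its columns in $E$. Indeed, primitivity would then give $y=xA$ with $A\in\Aut(T_0)=\{\pm1\}$.

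Choose $h\in\GL_g(\R)$ with $h^t(pT_0)h=1$, so that $xh$ and all the $yh$ have orthonormal columns. The first column of $h$ may point in any direction. By avoiding finitely many proper subspaces we can arrange that, for each $y\in Y$, the first column $c_y$ of $yh$ lies outside $E$. Since $\dim E^\perp=g+2$, we can then choose a $g$-dimensional subspace $E'\subset E^\perp$ such that no $c_y$ lies in $E\oplus E'$. Let $0<\delta<1$ be an upper bound for the lengths of the projections of the $c_y$ to $E\oplus E'$. Let $e'$ be a matrix whose columns form an orthonormal basis of $E'$, and put
\[ \xi=xh+\sqrt{-1}\,e'. \]
Then $\xi^t\xi=0$ and $(xh)^t\xi=1$. None of these choices depends on the weight.

Write $\Delta_j(A)$ for the upper left $j\times j$ minor of a matrix $A$. For $y\in Y$, the length of a row of $(yh)^t\xi$ is the length of the projection to $E\oplus E'$ of the corresponding column of $yh$. So all rows have length at most $1$, and the first has length at most $\delta$. Hadamard's inequality gives
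\begin{equation}\label{hadamard}
|\Delta_j((yh)^t\xi)|\leq\delta\qquad\text{for }y\in Y\text{ and }1\leq j\leq g.
\end{equation}

Now let $k$ be cohomological. Let $u\in V_k$ be a highest weight vector, and let $u^*$ be the linear form which is $1$ on $u$ and $0$ on the other weight spaces. With $\lambda_{g+1}=0$ we have the standard formula
\[ u^*(\rho_\lambda(A)u)=\prod_{j=1}^g\Delta_j(A)^{\lambda_j-\lambda_{j+1}}. \]
Define $P$ by \eqref{P} with this $\xi$ and $u$, and let $\Theta\in S_k(\Gamma_g)$ be the corresponding theta series. The frames $x$ and $-x$ contribute equally to $a_\Theta(T_0)$, by \eqref{units}. Hence
\[ u^*\bigl(\rho_\lambda(h^t)a_\Theta(T_0)\bigr)=2\eps(x)+\sum_{y\in Y}\eps(y)\prod_{j=1}^g\Delta_j((yh)^t\xi)^{\lambda_j-\lambda_{j+1}}. \]
By \eqref{hadamard}, the sum over $Y$ has absolute value at most $|Y|\,\delta^{\lambda_1}$. So $\Theta\neq0$ as soon as $|Y|\,\delta^{\lambda_1}<2$. Only finitely many $\lambda$ violate this inequality, and we arrive at the second theorem.

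\begin{thm}\label{fixed}
For each $g\geq1$ there are only finitely many cohomological weights $k$ with $S_k(\Gamma_g)=0$.
\end{thm}

\end{document}
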